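\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\dbar}{\overline\partial}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Id}{Id}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\renewenvironment{proof}{\par\noindent{\bf Proof:}\ }
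  {\ \rule{4pt}{4pt}\par\medskip}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\Large\bf Vector bundles of small rank\\[2mm]
on non-algebraic complex tori.}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}\small
Let $X$ be a simple non-algebraic complex torus of dimension $g\geq3$.
We prove an analogue of Hartshorne's splitting conjecture for $X$.
If $g\geq(5r)^6$, every holomorphic bundle of rank $r$ on $X$ becomes
an iterated extension of line bundles after an isogeny. No bound is
needed when $r=2$ or $g=3$. This determines which topological bundles
of rank two on $X$ admit a holomorphic structure. We make no
genericity assumption on $X$. We also prove that the projectivization
of a stable hyperholomorphic bundle of rank $r$ on an arbitrary
hyperk\"ahler torus comes, up to isogeny, from a quotient torus of
dimension at most $16r^2$.
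\end{quote}

\tableofcontents

\section{Introduction.}

\subsection{An overview}

Hartshorne conjectured that a bundle of rank two on a projective space
of large dimension is a sum of line bundles \cite{H}. The same question
can be asked in any fixed rank (see \cite{BV} for a recent account).
We answer the corresponding question for non-algebraic complex tori
which are {\bf simple}, that is, contain no proper subtori of positive
dimension.

On a non-algebraic manifold, a bundle need not have any coherent
subsheaves of smaller positive rank. Elencwajg and Forster found such
bundles on two-dimensional tori \cite{EF}. They are the main difficulty
in deciding which topological bundles admit a holomorphic structure.
For surfaces, this existence problem was studied by B\u anic\u a and
Le Potier \cite{BL}, and for two-dimensional tori by Toma \cite{T}.

In higher dimension, Voisin proved that $c_2$ vanishes for all coherent
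sheaves on a general four-dimensional torus of Weil type \cite{Vo}.
Verbitsky described the coherent sheaves on a generic torus of dimension
at least three \cite{V2}. In both cases the N\'eron--Severi group is
zero, and all Hodge classes in $H^4$ have degree zero for a suitable
K\"ahler form. Yang--Mills connections then have zero energy and are
flat. On a special torus this argument does not apply, because Hodge
classes of non-zero degree may exist.

Our main theorem has no hypothesis on the Hodge classes. A bundle $B$
of rank $r$ is called {\bf projectively flat} if $\PP(B)$ is given by
a representation $\pi_1(X)\to PU(r)$.

\begin{theorem}\label{main}
Let $X$ be a simple non-algebraic complex torus of dimension $g\geq3$,
and $E$ a reflexive coherent sheaf of rank $r$ on $X$. Assume that one
of the following conditions holds.
\begin{description}
\item[(i)] $g\geq(5r)^6$.
\item[(ii)] $E$ is a vector bundle of rank two.
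\item[(iii)] $g=3$.
\end{description}
Then $E$ is locally free and has a filtration by subbundles with
projectively flat quotients. Its pullback under a suitable isogeny
$X\to X$ is an iterated extension of line bundles.
\end{theorem}

This solves the existence problem in rank two on these tori.

\begin{corollary}\label{ranktwo}
On a simple non-algebraic torus of dimension at least three, a
holomorphic bundle of rank two is either an extension of line bundles,
or the direct image of a line bundle on an unramified double cover.
Thus a topological bundle of rank two admits a holomorphic structure
if and only if it is a sum, or such a direct image, of line bundles
with $c_1$ of type $(1,1)$.
\end{corollary}

The examples of \cite{EF} show that Corollary \ref{ranktwo} fails in
dimension two.

For hyperholomorphic bundles (see Definition \ref{hyperdef}), we obtain
a statement valid on all tori, including the algebraic and non-simple
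ones.

\begin{theorem}\label{hyper}
Let $X$ be a complex torus with a flat hyperk\"ahler structure, and $E$
a stable projectively hyperholomorphic bundle of rank $r$. Then there
are a quotient torus $X\to X'$ with $\dim_\C X'\leq16r^2$ and an integer
$n>0$ such that the pullback of $\PP(E)$ under multiplication by $n$
descends to $X'$, together with its connection.
\end{theorem}

\begin{remark}
We do not claim that the bounds $(5r)^6$ and $16r^2$ are optimal.
The proof of Theorem \ref{main} depends on $X$ being non-algebraic,
and gives no splitting theorem on abelian varieties or projective
spaces.
\end{remark}

Theorem \ref{main} is proven in three steps.

Translations of $X$ give deformations of $E$ whose classes
anticommute. Together with the Cayley--Hamilton identity, this implies
that the discriminant $\delta(E)\in H^4(X,\Q)$, contracted with any two
holomorphic vector fields, is a 2-form of rank at most $2r$
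(Proposition \ref{atiyah}). The anticommutation is a special case of
Kapranov's description of the Atiyah class as a Lie algebra action
\cite{K}.

Next, we show that a Hodge class with this property, on a simple torus
of large dimension, is a quadratic polynomial in a few N\'eron--Severi
classes (Corollary \ref{numerical}). We separate the 2-forms of small
rank from those of large rank, an idea familiar from the work of
Ananyan and Hochster \cite{AH}, and use Galois conjugation to remove
the former.

Finally, since $X$ is not algebraic, its tangent space has an orthogonal
summand on which these N\'eron--Severi classes have trace zero
(Proposition \ref{summand}). A certain coefficient of $\delta(E)$ then
vanishes. Up to a constant, it is the squared $L^2$-norm of a part of
the Yang--Mills curvature, so the curvature splits. Arguments of this
kind, where a cohomological equality forces a pointwise one, are used
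in \cite{V1} and \cite{Vo}. On a simple torus, the splitting forces
projective flatness (Theorem \ref{flat}).

\subsection{Contents}

\begin{itemize}
\item Section \ref{basics} fixes notation and recalls the results we
use on tori, reflexive sheaves and Yang--Mills metrics.
\item Section \ref{secatiyah} bounds the rank of the contractions of
the discriminant.
\item Section \ref{sechodge} studies Hodge classes satisfying this
bound. It uses only linear algebra. Its Appendix treats the cases
$r=2$ and $g=3$.
\item Section \ref{secns} constructs the splitting of the tangent
space. It does not depend on Sections \ref{secatiyah} and
\ref{sechodge}.
\item Section \ref{seccurv} proves Theorem \ref{main} and
Corollary \ref{ranktwo}.
\item Section \ref{sechyper} proves Theorem \ref{hyper}. Beyond
Section \ref{basics}, it needs only Proposition \ref{atiyah} and
Lemma \ref{local}.
\end{itemize}

\section{Basic definitions and results.}\label{basics}

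\subsection{Constant forms on a torus}

Let $X$ be a complex torus of dimension $g\geq3$. Write
\[
 Y=H_1(X,\C)=V\oplus\ov V,\qquad W=Y^*=H^1(X,\C),
\]
where $V$ is the space of holomorphic vector fields. We identify
$H^k(X,\C)$ with the space $\Lambda^kW$ of constant forms, and real
$(1,1)$-classes with Hermitian forms on $V$. A {\bf Hodge class} is a
rational class of type $(p,p)$. The space of Hodge classes in $H^2$ is
denoted by $\NS_\Q$, and its real span by $\NS_\R$.

The {\bf support} of $c\in\Lambda^kW$ is the smallest subspace
$\supp c\subset W$ such that $c\in\Lambda^k(\supp c)$. The rank of a
2-form is the dimension of its support. For a 2-form $x$ and $v\in Y$,
we write $xv=x(v,\cdot)\in W$. For a 4-form $c$, we write
$c(v,u)=c(v,u,\cdot,\cdot)\in\Lambda^2W$.

The group $\Aut(\C)$ acts semilinearly on $W=H^1(X,\Q)\otimes\C$.
The circle acts with weights $1$ and $-1$ on $V^*$ and $\ov V^*$.
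Let $\Gamma$ be the group generated by these two actions. It fixes all
Hodge classes. The $\Gamma$-invariant subspaces of $W$ are the
complexified rational Hodge substructures, which correspond to quotient
tori. This gives the following.

\begin{claim}\label{irreducible}
If $X$ is simple, the only $\Gamma$-invariant subspaces of $W$ are $0$
and $W$. In particular, a non-zero Hodge class of positive degree has
support $W$.
\end{claim}

\subsection{Reflexive sheaves and their discriminants}

If $X$ is simple and not algebraic, every proper analytic subset of $X$
is finite. Indeed, by \cite[Theorem 10.9]{U}, a proper subvariety of
positive dimension would be of general type, and the subtorus it
generates would be algebraic.

Let $U\subset X$ be the complement of a finite set. Then
$\pi_1(U)=\pi_1(X)$ and $H^4(U,\Q)=H^4(X,\Q)$. For a vector bundle $B$
on $X$, the restriction map
\begin{equation}\label{scheja}
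 H^q(X,B)\longrightarrow H^q(U,B)
\end{equation}
is bijective for $q\leq g-2$ and injective for $q=g-1$ (\cite{S}).

Let $E$ be a reflexive sheaf of rank $r$, locally free on $U$. For a
Hermitian metric on $E|_U$, denote by $\nabla$ the Chern connection,
and by $\Theta$ the trace-free part of
$\frac{\sqrt{-1}}{2\pi}\nabla^2$.

\begin{definition}
The {\bf discriminant} $\delta(E)\in H^4(X,\Q)$ is the class whose
restriction to $U$ is
$[\tr(\Theta\wedge\Theta)]=2\ch_2(E|_U)-c_1(E|_U)^2/r$.
\end{definition}

Choose a projective modification of $X$, isomorphic over $U$, with
smooth total space and on which $E$ modulo torsion is locally free.
Take a smooth metric on the resulting bundle. The direct image of
$\tr(\Theta\wedge\Theta)$ is a closed $(2,2)$-current on $X$. Hence
$\delta(E)$ is a Hodge class. By the $\partial\dbar$-lemma, $\delta(E)$
and $\tr(\Theta\wedge\Theta)$ also define the same Dolbeault class
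on $U$.

\begin{lemma}\label{average}
Let $\alpha$ be a smooth closed 4-form on $U$ with integrable
coefficients. Then the constant form obtained by averaging these
coefficients over $X$ is the cohomology class of $\alpha$.
\end{lemma}

\begin{proof}
Real four-dimensional subtori span $H_4(X,\R)$. Almost every translate
of such a subtorus lies in $U$. Integrate $\alpha$ over the translates
and apply Fubini's theorem.
\end{proof}

\subsection{Yang--Mills metrics}

A torsion-free sheaf $E$ is called {\bf irreducible} if it has no
coherent subsheaf of rank strictly between $0$ and $\rk E$. Such a
sheaf is stable for every K\"ahler form. Its reflexive hull is
irreducible as well.

\begin{theorem}[Bando--Siu, \cite{BS}]\label{bs}
Let $E$ be a stable reflexive sheaf on a compact K\"ahler manifold
$(X,\omega)$. Over its locally free locus, $E$ has a smooth
Hermitian--Einstein metric with square-integrable curvature.
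\end{theorem}

We call it the {\bf Yang--Mills metric}. For this metric, $\Theta$ is
primitive. Therefore
\begin{equation}\label{energy}
 \tr(\Theta\wedge\Theta)\wedge\omega^{g-2}=-C\,|\Theta|^2\omega^g,
 \qquad C>0.
\end{equation}
Also, $*\Theta$ is a constant multiple of $\Theta\wedge\omega^{g-2}$,
so $\Theta$ is covariantly closed and coclosed. When $\omega$ is a
constant form, the Yang--Mills metric is real analytic, since it solves
an analytic elliptic system.

\section{Contractions of the discriminant.}\label{secatiyah}

In this section the torus $X$ need not be simple.

\begin{proposition}\label{atiyah}
Let $E$ be a reflexive sheaf of rank $r$ on $X$ with finitely many
singular points, and $\delta=\delta(E)$. Assume that $E$ is locally
free or that $g\geq2r+3$. Then
\[
 \rk\delta(v,w)\leq2r\qquad\text{for all }v,w\in V.
\]
If $E$ is a vector bundle of rank two, then $\rk\delta(v,w)\leq2$.
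\end{proposition}

\begin{proof}
Work on the locally free locus $U$. Using the trivialization of the
bundles of forms, let $\nabla_v$ act on $E$-valued $(0,q)$-forms.
The commutator $b_v=[\nabla_v,\dbar]$ is the contraction of the
curvature with $v$, a $(0,1)$-form with values in $\End E$. Take the
commutator of the identity $\dbar^2=0$ with $\nabla_v$, and then with
$\nabla_w$. This gives
\[
 \dbar b_v=0,\qquad b_vb_w+b_wb_v=-\dbar(\nabla_wb_v).
\]
Let $a_v$ be the trace-free part of $b_v$. Scalar 1-forms anticommute
with all matrix-valued 1-forms, so in the algebra $H^*(U,\End E)$
we have
\[
 a_va_w=-a_wa_v,\qquad a_v^2=0.
\]
Thus $u=a_va_w$ satisfies $u^2=0$ in cohomology, and the forms
$\tr(u^j)$ are $\dbar$-exact for $j\geq2$.

Locally, $u$ is an $r\times r$ matrix over the commutative ring of even
forms. Newton's formula for $\tr\Lambda^{r+1}u=0$ expresses
$(\tr u)^{r+1}$ as a polynomial in the closed forms $\tr(u^j)$, and
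each monomial has a factor with $j\geq2$. Hence $(\tr u)^{r+1}$ is
$\dbar$-exact.

The form $\tr u$ is a non-zero constant multiple of the contraction of
$\tr(\Theta\wedge\Theta)$ with $v$ and $w$. Therefore
$\delta(v,w)^{r+1}$ vanishes in $H^{2r+2}(U,\mathcal O)$. Either $U=X$
or the map \eqref{scheja} is injective in this degree, so this constant
form is zero. This means that $\rk\delta(v,w)\leq2r$.

Trace-free $2\times2$ matrices satisfy $AB+BA=\tr(AB)\Id$. For
matrix-valued 1-forms this reads $a_va_w-a_wa_v=(\tr u)\Id$. So for
$r=2$ we have $2u=(\tr u)\Id$ in cohomology, and $u^2=0$ gives
$\delta(v,w)^2=0$.
\end{proof}

\section{Hodge classes with contractions of small rank.}
\label{sechodge}

\subsection{Decomposition into products}

\begin{lemma}\label{products}
Let $c$ be a real constant $(2,2)$-form, and $\rho$ the maximum of
$\rk c(v,w)$ over $v,w\in V$. Then $c$ is a sum of at most
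$\rho^2+3\rho$ products of two complex $(1,1)$-forms.
\end{lemma}

\begin{proof}
Let the maximum be attained at $(v_0,w_0)$. Choose a decomposition
$V=V_0\oplus V_1$ such that $\ov V_1$ is the kernel of $c(v_0,w_0)$ on
$\ov V$. Then $\dim V_0=\rho$. On $\ov V_0\oplus\ov V_1$, write
\[
 c(v,w)=\begin{pmatrix}A(v,w)&B(v,w)\\-B(v,w)^t&C(v,w)\end{pmatrix}.
\]
At $(v_0,w_0)$ we have $B=C=0$, and $A=A_0$ is invertible. Since the
rank is maximal, $C=-B^tA^{-1}B$ near this point. Evaluate at
$(v_0+sv,w_0+s'w)$ and take the coefficient of $ss'$:
\[
 C(v,w)=-B(v,w_0)^tA_0^{-1}B(v_0,w)-B(v_0,w)^tA_0^{-1}B(v,w_0).
\]
Thus there are bilinear forms $x_j,y_j$ such that
\[
 c(v,w,\ov a,\ov b)=\sum_{j=1}^{\rho}
 \bigl(x_j(v,\ov a)\,y_j(w,\ov b)-x_j(v,\ov b)\,y_j(w,\ov a)\bigr)
\]
for $\ov a,\ov b\in\ov V_1$. Antisymmetrizing in $v$ and $w$, we see
that the restriction of $c$ to $V\oplus\ov V_1$ is a sum of $\rho$
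products. As $c$ is real, the same holds on $V_1\oplus\ov V$.

Let $p$ and $\ov p$ be the coordinate projections of
$Y=V_0\oplus V_1\oplus\ov V_0\oplus\ov V_1$ with kernels $V_0$ and
$\ov V_0$. Then
\[
 c=p^*c+\ov p^*c-p^*\ov p^*c+(1-p^*)(1-\ov p^*)c.
\]
Each of the first three terms is a sum of $\rho$ products. Every
monomial of the last term contains a coordinate of $V_0$ and a
coordinate of $\ov V_0$, so this term is a sum of $\rho^2$ products.
\end{proof}

\subsection{Locally dependent 2-forms}

Part (i) of the next lemma is known; see \cite{A} and \cite{BrS}.

\begin{lemma}\label{local}
Let $M\subset\Lambda^2W$ be a subspace with $\dim Mv\leq k$ for all
$v\in Y$.
\begin{description}
\item[(i)] If $\dim M>k$, then $M$ contains a non-zero form of rank at
most $k$.
\item[(ii)] The supports of all forms in $M$ of rank at most $s$ span
a space of dimension at most $ks$.
\end{description}
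\end{lemma}

\begin{proof}
For (i), choose $v$ with $\dim Mv$ maximal, and a non-zero $x\in M$ with
$xv=0$. If $xu\notin Mv$ for some $u$, then $\dim M(v+tu)>\dim Mv$ for
small $t\neq0$. Hence $\supp x\subset Mv$.

If (ii) fails, we can choose $x_1,\dots,x_{k+1}\in M$ of rank at most
$s$ such that $\supp x_j$ is not contained in $\sum_{i<j}\supp x_i$.
For general $v$, none of the $x_jv$ lies in the corresponding sum.
These $k+1$ vectors are then independent, a contradiction.
\end{proof}

\subsection{Rationality of the factors}

\begin{proposition}\label{rational}
Let $X$ be simple, and $c\in H^4(X,\Q)$ a quadratic polynomial in $m$
complex $(1,1)$-classes. If $g>5m^3$, then $c$ is a rational quadratic
polynomial in at most $m$ elements of $\NS_\Q$.
\end{proposition}

\begin{proof}
For a subspace $P\subset\Lambda^2W$ of dimension at most $m$ and a
symmetric tensor $Q=\sum Q^{ij}x_i\otimes x_j\in S^2P$, put
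\[
 [Q]=\sum Q^{ij}x_i\wedge x_j,\qquad
 Q_{v,u}=\sum Q^{ij}x_i(v,u)\,x_j\in P\quad(v,u\in Y).
\]
By the Leibniz rule, $[Q](v,u)-2Q_{v,u}$ is supported in $Pv+Pu$. Hence
\begin{equation}\label{leibniz}
 \rk\bigl([Q](v,u)-2Q_{v,u}\bigr)\leq2m.
\end{equation}
Fix $P\subset H^{1,1}(X)$ and $Q\in S^2P$ with $[Q]=c$. After shrinking
$P$, we may assume that $Q$ is non-degenerate. Its inverse is a
symmetric form $B$ on $P$ satisfying $B(x,Q_{v,u})=x(v,u)$.

\smallskip
{\bf Step 1.} Call a pair $(v,u)\in Y\times Y$ {\bf small} if
$\rk c(v,u)\leq2m$. Let $M\subset\Lambda^2W$ be the space of 2-forms
vanishing on all small pairs. It depends only on $c$, so it is
$\Gamma$-invariant.

If $u$ annihilates $Pv$, then $Q_{v,u}=0$, and $(v,u)$ is small by
\eqref{leibniz}. Therefore $Mv\subset Pv$, and $\dim Mv\leq m$.
By Lemma \ref{local} (ii), the supports of the elements of $M$ of rank
at most $10m^2$ span a space of dimension at most $10m^3<2g$. This
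space is $\Gamma$-invariant, hence zero. Thus
\begin{equation}\label{high}
 \rk x>10m^2\qquad\text{for all non-zero }x\in M.
\end{equation}
By Lemma \ref{local} (i), $\dim M\leq m$. If $Q'\in S^2M$ is non-zero,
then $Q'_{v,u}\neq0$ for some $v,u$. Applying \eqref{leibniz} and
\eqref{high}, we get
\begin{equation}\label{bigsupport}
 \dim\supp[Q']>10m^2-2m\geq8m^2 .
\end{equation}

\smallskip
{\bf Step 2.} Let $P_0\subset P$ be spanned by the forms of rank at most
$4m$, and let $P_1$ be its $B$-orthogonal. All forms of $P_0$ are
supported in one subspace $L\subset W$ with $\dim L\leq4m^2$.

If $(v,u)$ is small, then $Q_{v,u}\in P_0$ by \eqref{leibniz}. So
$x(v,u)=B(x,Q_{v,u})=0$ for $x\in P_1$. This shows that $P_1\subset M$.
By \eqref{high}, $P_0\cap P_1=0$. Hence $P=P_0\oplus P_1$ and
$Q=Q_0+Q_1$, where $Q_i\in S^2P_i$ is non-degenerate.

\smallskip
{\bf Step 3.} Let $\gamma\in\Gamma$. Since $\gamma c=c$, we have
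\[
 [\gamma Q_1-Q_1]=[Q_0]-\gamma[Q_0].
\]
The right side is supported in $L+\gamma L$, of dimension at most
$8m^2$. The tensor $\gamma Q_1-Q_1$ lies in $S^2M$, so it vanishes by
\eqref{bigsupport}. Thus $Q_1$ and $[Q_0]$ are $\Gamma$-invariant.
Since $L\neq W$, Claim \ref{irreducible} gives $[Q_0]=0$.

We conclude that $c=[Q_1]$, with $Q_1$ a rational tensor. The space
$P_1$ is the image of $Q_1$, so it is defined over $\Q$. It consists of
$(1,1)$-classes, hence it is spanned by elements of $\NS_\Q$.
\end{proof}

\begin{corollary}\label{numerical}
Let $X$ be simple, $r\geq2$ and $g\geq(5r)^6$. Let $E$ be a reflexive
sheaf of rank at most $r$ with finitely many singular points. Then
$\delta(E)$ is a quadratic polynomial in at most $14r^2$ elements of
$\NS_\Q$.
\end{corollary}

\begin{proof}
By Proposition \ref{atiyah} and Lemma \ref{products}, $\delta(E)$ is a
quadratic polynomial in at most $2(4r^2+6r)\leq14r^2$ complex
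$(1,1)$-classes. Since $5(14r^2)^3<(5r)^6$,
Proposition \ref{rational} applies.
\end{proof}

\subsection{Appendix: rank two and dimension three}

\begin{proposition}\label{square}
Let $X$ be simple, and $c\in H^4(X,\Q)$ a non-zero Hodge class. Assume
that $g=3$, or that $\rk c(v,w)\leq2$ for all $v,w\in V$. Then $c$ is a
multiple of $x^2$ for some $x\in\NS_\Q$.
\end{proposition}

\begin{proof}
If $g=3$, Poincar\'e duality turns $c$ into a rational bivector of type
$(1,1)$. It is non-degenerate because $X$ is simple. Its inverse $x$
lies in $\NS_\Q$, and a Darboux basis shows that $c$ is proportional
to $x^2$.

Let $g\geq4$. Consider $c$ as a linear map
$\Lambda^2V\to\Lambda^2\ov V^*$. By Claim \ref{irreducible},
$\supp c=W$. Also, the 1-forms dividing $c$ span a $\Gamma$-invariant
space of dimension at most four, which must be zero. Thus:
\begin{description}
\item[(*)] the image of $c$ lies neither in $\Lambda^2S$ for a proper
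subspace $S\subset\ov V^*$, nor in $\eta\wedge\ov V^*$ for a 1-form
$\eta$.
\end{description}
The linear space $c(v,V)$ consists of decomposable 2-forms. Such a space
either has a common linear factor, or equals $\Lambda^2S$ with
$\dim S=3$. For general $v$ its dimension is at least two. Otherwise
the line $c(v,V)=\C\,c(v,w)=c(w,V)$ would be independent of the general
vector $v$, contrary to (*). There are two cases.

\smallskip
{\bf Case 1.} For general $v$, the space $c(v,V)$ has a common factor
$\eta(v)$. It is unique up to a scalar, so we may take
$\eta:V\to\ov V^*$ to be a homogeneous polynomial map with coprime
components. Let $Z\subset\PP(\ov V^*)$ be the closure of its image.
By (*), $Z$ is not a point. Hence
\[
 c(v,w)=f(v,w)\,\eta(v)\wedge\eta(w)
\]
for a rational function $f$. By (*) again, $Z$ spans $\PP(\ov V^*)$.

Fix a general $w$. Then $c(v,w)=\ell(v)\wedge\eta(w)$ for a linear map
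$\ell:V\to\ov V^*/\C\eta(w)$. So the projection of $Z$ from the point
$\eta(w)$ is a linear space. If $Z$ were a curve, it would lie in a
plane, which is impossible for $g\geq4$. Thus $\dim Z\geq2$, and
$\eta(v)\wedge\eta(w)$ vanishes only in codimension at least two.
It follows that $f$ is a polynomial. Comparing degrees, we find that
$f$ is constant and $\eta$ is linear.

This means that $c=x^2$ for a complex $(1,1)$-form $x$, of rank
$2g\geq8$. The form $x$ is unique up to sign. Indeed, suppose that
$(x-x')\wedge(x+x')=0$ with both factors non-zero. Multiplication by a
2-form of rank at least six is injective on 2-forms, so both factors
have rank at most four. Their sum has rank at least eight, so their
supports are independent and their product is non-zero. This
contradiction proves uniqueness. Hence the line $\C x$ is
$\Aut(\C)$-invariant, and is spanned by an element of $\NS_\Q$.

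\smallskip
{\bf Case 2.} For general $v$, we have $c(v,V)=\Lambda^2S(v)$ with
$\dim S(v)=3$. We show that this case does not occur.

Fix general $v,w$. By (*), $S(v)\neq S(w)$. Both spaces contain
$\supp c(v,w)$, so their sum has dimension four. For general $u$, the
supports of $c(v,u)$ and $c(w,u)$ are distinct planes in $S(u)$.
Hence $S(u)\subset S(v)+S(w)$, and (*) gives $g=4$.

A volume form $\varepsilon$ on $\ov V$ identifies $\Lambda^2\ov V^*$
with $\Lambda^2\ov V$. This preserves (*) and exchanges the two cases.
The argument of Case 1 gives an isomorphism $V\cong\ov V$ under which
$c(v,w,\ov a,\ov b)=\varepsilon(v,w,\ov a,\ov b)$.

Let $\mathfrak s\subset\End(Y)$ be the Lie algebra annihilating $c$.
It is defined over $\Q$. It contains the complex structure $I$, and
$\mathfrak{sl}_4$ acting diagonally on $V\oplus\ov V$. For
$A\in\Hom(V,\ov V)\cong\End(\C^4)$, the equation $A\cdot c=0$ reads
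\[
 \varepsilon\bigl(v_1,v_2,v_3,(\tr A-A)\ov a\bigr)=0
 \qquad\text{for all }v_1,v_2,v_3,\ov a.
\]
This forces $A=0$. The same holds for $\Hom(\ov V,V)$. Since
$\mathfrak s$ is graded by $\ad I$, the element $I$ is central in
$\mathfrak s$. By Schur's lemma, a central element acts by scalars on
$V$ and $\ov V$. They are opposite, because it annihilates $c$. So the
centre of $\mathfrak s$ is $\C I$, and a non-zero multiple of $I$ is
rational. Then the complex line through a lattice vector is a subtorus,
and $X$ is not simple.
\end{proof}

\section{N\'eron--Severi classes on non-algebraic tori.}\label{secns}

\begin{definition}
Let $N\subset\NS_\R$ be a subspace. An {\bf $N$-splitting} is a
Hermitian metric on $V$ with an orthogonal decomposition
$V=V'\oplus V''$ into non-zero subspaces, such that every $x\in N$
satisfies
\[
 x(V',\ov{V''})=0,\qquad \tr\bigl(x|_{V'}\bigr)=0.
\]
\end{definition}

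\begin{proposition}\label{summand}
Let $X$ be simple and not algebraic, and let $N\neq0$ be spanned by $m$
elements of $\NS_\Q$. If $m=1$, or if $g\geq8(m+2)^2$, then there exists
an $N$-splitting.
\end{proposition}

\begin{proof}
Fix a non-zero rational class $h\in N$. It is non-degenerate because
$X$ is simple, and indefinite because $X$ is not algebraic. If $m=1$,
declare orthonormal a basis in which $h$ is diagonal with entries
$\pm1$. Let $V'$ be spanned by one positive and one negative basis
vector. Since $g\geq3$, this is an $N$-splitting.

For the general case, we use the following consequence of the
separation theorem for convex cones.
\begin{description}
\item[(**)] If a real space of Hermitian forms contains no non-zero
semipositive form, then all its elements have trace zero for some
Hermitian metric.
\end{description}
Let $D=\End(X)\otimes\Q$ and $D_\R=D\otimes\R$. Since $X$ is simple,
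$D$ is a division algebra, and $\dim_\Q D\leq2g$. Taking adjoints with
respect to $h$ gives an anti-involution $\dagger$ of $D$, and
\[
 \NS_\R=\{h(b\,\cdot,\cdot)\ :\ b\in D_\R,\ b^\dagger=b\}.
\]
Thus $\NS_\R$ is preserved by pullback under $D_\R$. Also, two
$D$-submodules of $V$ which are orthogonal for $h$ are orthogonal for
all of $\NS_\R$.

\smallskip
{\bf Case 1.} The space $\NS_\R$ contains a non-zero semipositive form.
Choose one of maximal rank, $y=h(b\,\cdot,\cdot)$, and put
$V'=\ker y=\ker b$. Then $V'\neq V$. Also $V'\neq0$, since otherwise a
rational class near $y$ would be a polarization.

For $a\in D_\R$, the form $y+a^*y$ is semipositive. Maximality of the
rank gives $aV'\subset V'$. Hence $V'$ is the common kernel of the
two-sided ideal generated by $b$. This ideal is $\dagger$-invariant and
$D_\R$ is semisimple, so it is generated by a central idempotent
$e=e^\dagger$. Put $V''=eV$. The decomposition $V=V'\oplus V''$ is
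orthogonal for $\NS_\R$.

If $z\in\NS_\R$ is semipositive on $V'$, then $y+(1-e)^*z$ is
semipositive. By maximality, $z|_{V'}=0$. So (**) gives the required
metric on $V'$. On $V''$ we take any metric.

\smallskip
{\bf Case 2.} The space $\NS_\R$ contains no non-zero semipositive form.
The algebra $D\otimes\C$ is a product of matrix algebras $M_d(\C)$,
with $d^2\leq2g$. So the simple submodules of $V$ have dimension $d$.

A simple submodule $S$ is either non-degenerate or isotropic for $h$.
In the second case, some simple submodule $S'$ pairs perfectly with
$S$, and $S\oplus S'$ is non-degenerate. Passing to orthogonal
complements, we obtain an $h$-orthogonal decomposition into submodules
\[
 V=V_1\oplus\dots\oplus V_n,\qquad 0<\dim V_j\leq2d.
\]
Here $n\geq g/(2d)\geq\sqrt{g/8}\geq m+2$.

By (**), some positive definite tensor $\pi\in V\otimes\ov V$
annihilates $N$. Its diagonal blocks $\pi_j\in V_j\otimes\ov V_j$ are
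positive definite. They define functionals $t_j\in N^*$, and
$\sum t_j=0$ because the forms of $N$ are block diagonal.
By Carath\'eodory's theorem, there is a non-empty set $J$ of at most
$m+1$ indices such that $\sum_{j\in J}\lambda_jt_j=0$ with
$\lambda_j>0$. Take $V'=\bigoplus_{j\in J}V_j$, with the metric inverse
to $\sum_{j\in J}\lambda_j\pi_j$. Let $V''$ be the sum of the remaining
blocks, with any metric. It is non-zero since $n\geq m+2$.
\end{proof}

\section{Splitting of the Yang--Mills curvature.}\label{seccurv}

\subsection{A criterion of projective flatness}

The following theorem holds in any rank.

\begin{theorem}\label{flat}
Let $X$ be simple and not algebraic, and $E$ an irreducible reflexive
sheaf on $X$. Assume that $\delta(E)=0$, or that $\delta(E)$ is a
quadratic polynomial in the elements of a subspace $N\subset\NS_\R$
which admits an $N$-splitting. Then $E$ is a projectively flat vector
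bundle.
\end{theorem}

\begin{proof}
Let $U$ be the locally free locus of $E$. Give $X$ a flat K\"ahler
metric; if $\delta(E)\neq0$, take the metric of the $N$-splitting.
Since $E$ is irreducible, it has a Yang--Mills metric. If
$\delta(E)=0$, then $\Theta=0$ by Lemma \ref{average} and
\eqref{energy}, and we pass to Step 4.

\smallskip
{\bf Step 1: the curvature splits.} Take unitary coordinates $z_\alpha$
on $V'$ and $z_\beta$ on $V''$. Write
$\Theta=\sqrt{-1}\sum\Theta_{ij}\,dz_i\wedge d\ov z_j$, so that
$\Theta_{ji}=\Theta_{ij}^*$. For a $(2,2)$-form $c$, let $\tau(c)$ be the
sum, over all $\alpha$ and $\beta$, of the coefficients of
\[
 (\sqrt{-1}\,dz_\alpha\wedge d\ov z_\alpha)\wedge
 (\sqrt{-1}\,dz_\beta\wedge d\ov z_\beta).
\]
The forms $x,y\in N$ are block diagonal, hence
\[
 \tau(x\wedge y)=\tr(x|_{V'})\tr(y|_{V''})+\tr(y|_{V'})\tr(x|_{V''})=0.
\]
So $\tau(\delta(E))=0$. Put $f=\sum_\alpha\Theta_{\alpha\alpha}$.
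Primitivity gives $\sum_\beta\Theta_{\beta\beta}=-f$, and therefore
\[
 \tau\bigl(\tr(\Theta\wedge\Theta)\bigr)
 =2\sum_{\alpha,\beta}\tr\bigl(\Theta_{\alpha\alpha}\Theta_{\beta\beta}
   -\Theta_{\alpha\beta}\Theta_{\beta\alpha}\bigr)
 =-2|f|^2-2\sum_{\alpha,\beta}|\Theta_{\alpha\beta}|^2.
\]
By Lemma \ref{average}, this function has average zero. Hence all
$\Theta_{\alpha\beta}$ vanish. In other words,
$\Theta=\Theta'+\Theta''$, where $\Theta'$ involves only the
differentials of the coordinates of $V'$, and $\Theta''$ only those
of $V''$.

\smallskip
{\bf Step 2: each summand generates a flat bundle.} We now regard $V'$
and $V''$ as spaces of real constant vector fields. For $v'\in V'$ and
$v''\in V''$, the operators $\nabla_{v'}$ and $\nabla_{v''}$ commute on
$\End E$. The Bianchi identity gives $\nabla_{v''}\Theta'=0$.
By induction, every iterated covariant derivative $s$ of a coefficient
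of $\Theta'$, taken along constant fields, is parallel along $V''$.
In particular, $[\Theta'',s]=0$.

Let $H'_p\subset\End E_p$ be the complex span of the values at $p$ of
all these sections $s$, including the coefficients themselves.
The connection is real analytic. So a covector annihilating $H'_p$
still annihilates every $s$ after parallel transport along a line
segment, by Taylor's formula. Hence $H'$ is a parallel subbundle of
$\End E$ over $U$. Its curvature, normalized as $\Theta$ is, equals
\[
 \Phi=\ad\Theta|_{H'}=\ad\Theta'|_{H'}.
\]
By Lemma \ref{average}, the average of $\tr(\Phi\wedge\Phi)$ is the
rational class $2\ch_2(H')$. It has type $(2,2)$ and involves only the
coordinates of $V'$. By Claim \ref{irreducible}, it is zero. Since
$\Phi$ is primitive, \eqref{energy} applies to it and gives $\Phi=0$.
Thus $H'$ is flat. In the same way, $\Theta''$ takes values in a flat
parallel subbundle $H''$.

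\smallskip
{\bf Step 3: the curvature vanishes.} The form $\Theta$ is closed and
coclosed, with values in the flat unitary bundle $H'+H''$. This bundle
extends to $X$, because $\pi_1(U)=\pi_1(X)$. In a local flat frame, the
coefficients of $\Theta$ are square-integrable harmonic functions.
In real dimension at least four, isolated singularities of such
functions are removable. Hence each $\Theta_{ij}$ is a harmonic section
over the compact manifold $X$, and so it is parallel.

A parallel endomorphism of $E|_U$ is holomorphic, and extends to $E$ by
reflexivity. Its eigenspaces define subsheaves of $E$, so it is a
scalar. As $\Theta$ is trace-free, $\Theta=0$.

\smallskip
{\bf Step 4: local freeness.} A small punctured ball around a point of
$X\setminus U$ is simply connected. On it, the parallel sections of the
flat bundle $\End E$ form a full matrix algebra. They extend over the
puncture. Therefore $E\cong L^{\oplus\rk E}$ on the ball, with $L$
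reflexive of rank one, hence locally free. This also extends the flat
structure of $\PP(E)$ over the puncture.
\end{proof}

\subsection{Proof of the main theorem}

We prove Theorem \ref{main}. The case $r=1$ is clear. Choose a
filtration $0=E_0\subset E_1\subset\dots\subset E_k=E$ with irreducible
torsion-free quotients, and let $B_j$ be the reflexive hull of
$E_j/E_{j-1}$. All these sheaves are locally free outside a finite set.
Let $U$ be its complement.

We claim that each $B_j$ is a projectively flat bundle. By
Theorem \ref{flat}, we may assume that $\delta(B_j)\neq0$, and it is
enough to find a suitable $N$-splitting.

In case (i), Corollary \ref{numerical} expresses $\delta(B_j)$ through
$m\leq14r^2$ elements of $\NS_\Q$, and $8(m+2)^2\leq(5r)^6\leq g$.
In case (iii), Proposition \ref{square} does the same with $m=1$.
In case (ii), the condition $\delta(B_j)\neq0$ forces $B_j=E$, and
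Propositions \ref{atiyah} and \ref{square} again give $m=1$. In each
case, Proposition \ref{summand} provides the splitting.

Over $U$, the sheaf $E$ is an iterated extension of the bundles $B_j$.
By \eqref{scheja} with $q=1$, the successive extension classes extend
to $X$. We obtain a bundle on $X$, filtered by subbundles with quotients
$B_j$, and isomorphic to $E$ over $U$. Since $E$ is reflexive, the
isomorphism extends to $X$.

It remains to split a projectively flat bundle of rank $s$ by an
isogeny. The group $\pi_1(X)$ is abelian, so lifts to $U(s)$ of the
monodromy transformations commute up to $s$-th roots of unity. On the
subgroup $s\pi_1(X)$ they commute, and can be diagonalized
simultaneously. Hence the pullback of every $B_j$ under multiplication
by $r!$ is a sum of line bundles. Theorem \ref{main} is proven.
\rule{4pt}{4pt}

\medskip
To deduce Corollary \ref{ranktwo}, we need only consider a projectively
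flat bundle of rank two. Its monodromy is an abelian subgroup of
$PU(2)=SO(3)$. If this subgroup lies in a circle, the bundle is a sum of
line bundles. Otherwise it is the Klein four-group. Then the bundle
splits on a double cover into two line bundles exchanged by the deck
transformation, so it is the direct image of either of them. The
topological statement follows, since extensions split topologically and
a line bundle is holomorphic exactly when $c_1$ has type $(1,1)$.
\rule{4pt}{4pt}

\section{Hyperholomorphic bundles on tori.}\label{sechyper}

Let $X$ be any complex torus with a flat hyperk\"ahler structure
$I,J,K$, where $I$ is the given complex structure. The group $SU(2)$ of
unit quaternions acts on differential forms.

\begin{definition}[\cite{V1}]\label{hyperdef}
A stable bundle $E$ on $X$ is {\bf projectively hyperholomorphic} if the
trace-free curvature $\Theta$ of its Yang--Mills metric is
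$SU(2)$-invariant.
\end{definition}

The rest of this section is the proof of Theorem \ref{hyper}. We may
assume that $g\geq3$. Put $\delta=\delta(E)$.

\subsection{The support of the curvature}

For $v,y\in V$, we have $J\ov v\in V$ and $Jy\in\ov V$. Since $\Theta$
is Hermitian and $J$-invariant,
\[
 \Theta(J\ov v,Jy)=\Theta(v,\ov y)^*,\qquad
 \Theta(J\ov v,\ov y)=-\Theta(v,Jy)^*.
\]
Lemma \ref{average} therefore gives, with a non-zero constant $C$,
\begin{equation}\label{positive}
 \delta(v,J\ov v,\ov y,Jy)=
 C\int_X\bigl(|\Theta(v,\ov y)|^2+|\Theta(v,Jy)|^2\bigr).
\end{equation}
So $\Theta(v,\ov y)$ vanishes identically whenever $\ov y$ lies in the
kernel of $\delta(v,J\ov v)$. By Proposition \ref{atiyah}, this kernel
has codimension at most $2r$ in $\ov V$.

Let $M\subset\Lambda^2W$ be the smallest subspace such that $\Theta$ is
a section of $M\otimes\End E$. We have just shown that $\dim Mv\leq2r$
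for $v\in V$. Since $M$ is stable under complex conjugation,
$\dim Mv\leq4r$ for all $v\in Y$.

The covariant derivatives of $\Theta$ are also sections of
$M\otimes\End E$. Consider the Bianchi identity
\[
 (\nabla_v\Theta)(a,b)=(\nabla_a\Theta)(v,b)-(\nabla_b\Theta)(v,a).
\]
The right side vanishes when $a$ and $b$ annihilate $Mv$. Thus, at each
point, every matrix entry of $\nabla_v\Theta$ is an element of $M$ with
an isotropic subspace of codimension at most $4r$. Its rank is at most
$8r$. By Lemma \ref{local} (ii), all these entries lie in $\Lambda^2L$,
for one subspace $L\subset W$ with $\dim L\leq32r^2$.

The image of $\Theta$ in $(\Lambda^2W/\Lambda^2L)\otimes\End E$ is
therefore parallel. It is trace-free and $E$ is stable, so it vanishes.
In particular, $\supp\delta\subset L$.

\subsection{Descent to a quotient torus}

The space $\supp\delta$ is $\Gamma$-invariant. Hence it equals
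$H^1(X',\C)$ for a quotient torus $X'=X/T$, and $\dim_\C X'\leq16r^2$.
If $v\in V$ is tangent to $T$, its contraction with $\delta$ is zero.
By \eqref{positive}, its contraction with $\Theta$ is zero too.

It follows that the horizontal lifts to $\PP(E)$ of the constant fields
tangent to $T$ commute and preserve the connection. They integrate to an
action of the universal cover of $T$. The lattice $\pi_1(T)$ acts by
parallel unitary automorphisms of $\PP(E)$ over $X$. Such automorphisms
form a compact Lie group, whose Lie algebra consists of parallel
trace-free endomorphisms of $E$. Since $E$ is stable, the group is
finite. Let $n$ be its order.

On the pullback of $\PP(E)$ under multiplication by $n$, the lattice
$\pi_1(T)$ acts trivially. So $T$ itself acts, with horizontal orbits
and preserving the connection. The quotient by $T$ is the required
projective bundle with connection on $X'$. Theorem \ref{hyper} is
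proven. \rule{4pt}{4pt}

\end{document}
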